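\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\I}{{\rm i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\FG}{F_{\rm GUE}}
\newcommand{\KPZ}{{\rm KPZ}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[The scaling function of the $SU(\infty)$ Landau--Lifshitz chain]{The exact scaling function of the stationary $SU(\infty)$ Landau--Lifshitz chain}
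\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the infinite-temperature spin correlation function of the integrable $SU(n)$ Landau--Lifshitz chain in discrete time, in the limit $n\to\infty$. At every finite time $t$ it is given by a sum of ratios of Toeplitz determinants. As $t\to\infty$ it spreads on the scale $t^{2/3}$, and its cumulative sums converge to an explicit Painlev\'e II expression. Simulations have identified the scaling function of such chains with the Pr\"ahofer--Spohn function of the stationary KPZ equation, independently of the symmetry group. We prove that this identification is false at $n=\infty$. The correct function is obtained from the KPZ one by deleting the Tracy--Widom factor from the formula for the Baik--Rains distribution.

The proof encodes the dynamics in a projection operator. Its average satisfies closed loop equations, which we solve by orthogonal polynomials on the unit circle.
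\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ}
\[
\partial_T\mathcal H=\tfrac12\partial_X^2\mathcal H+\tfrac12(\partial_X\mathcal H)^2+\eta
\]
describes an interface driven by space-time white noise $\eta$. It is stationary when started from a two-sided Brownian motion. Borodin, Corwin, Ferrari and Vet\H o \cite{BCFV} computed the law of the stationary height. They showed that at $X=2w(T/2)^{2/3}$ the centered height, divided by $(T/2)^{1/3}$, converges to the Baik--Rains distribution \cite{BR}
\begin{equation}\label{BR}
F_w(r)=\frac{\partial}{\partial r}\Big(v(r+w^2,w)\,\FG(r+w^2)\Big).
\end{equation}
Here $\FG$ is the Tracy--Widom distribution and $v$ is recalled in Definition~\ref{defa}. The variance $g(w)$ of $F_w$ determines the scaling function $f_\KPZ=\frac14g''$ of Pr\"ahofer and Spohn \cite{PS}, which describes stationary space-time correlations in the KPZ class. We write $\Phi_\KPZ=\frac12+\frac14g'$ for its distribution function.

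Since 2019 the function $f_\KPZ$ has also been reported in systems that contain no noise: integrable spin chains with a non-abelian symmetry, of which the Heisenberg magnet is the basic example. The reported agreement is close, and it does not seem to depend on the symmetry group. It has not been derived, and it has not been known whether it is exact.

We answer this question for the $SU(n)$ chain of Krajnik, Ilievski and Prosen \cite{KIP} in the limit of large $n$. Let $n$ be even. A \emph{spin} is a Hermitian $n\times n$ matrix with $S^2=1$ and $\Tr S=0$. Fix $\tau>0$ and define the \emph{gate}
\begin{equation}\label{gate}
(S,R)\longmapsto(JRJ^{-1},JSJ^{-1}),\qquad J=S+R+\I\tau .
\end{equation}
The configuration $(S_x(t+1))_{x\in\Z}$ is obtained from $(S_x(t))_{x\in\Z}$ by applying the gate to all pairs $(x,x+1)$ with $x\equiv t\pmod 2$. The initial spins are independent, with the unitarily invariant law. For $n=2$ this is the classical Heisenberg chain of \cite{KP}. The correlation function is
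\[
C_n(x,t)=\frac1n\,\EE\Tr\big(S_x(t)S_0(0)\big).
\]
The next two theorems summarize Proposition~\ref{free} and Theorems~\ref{limit} and~\ref{compare}.

\begin{theorem}\label{intro1}
For every $\tau>0$ and $w\in\R$,
\[
\lim_{t\to\infty}\lim_{n\to\infty}\ \sum_{x\le w(2\tau^2t^2)^{1/3}}C_n(x,t)=\Phi(w)=\tfrac12+\tfrac14\V'(w),
\]
where $\V(w)$ is the variance of the distribution $\frac{\partial}{\partial r}v(r+w^2,w)$, that is, of \eqref{BR} with the factor $\FG$ deleted.
\end{theorem}

\begin{theorem}\label{intro2}
The function $\Phi$ is not an affine rescaling of $\Phi_\KPZ$. Both tails decay like $\exp(-\frac8{27}w^3)$, but
\[
\frac{1-\Phi(w)}{1-\Phi_\KPZ(w)}\sim\frac{2w^3}{27}\qquad\text{as }w\to\infty .
\]
\end{theorem}

Thus the chain has the KPZ exponent $2/3$, and its scaling function is built from the same Painlev\'e II functions as $f_\KPZ$, but the two functions differ. As far as we know, this is the first explicit formula for the scaling function of a superdiffusive integrable chain. The inner limit is also explicit at every finite time (Theorem~\ref{exact}).

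The order of the limits is a real restriction. We do not prove that they can be exchanged. Our results show that convergence to $\Phi_\KPZ$ cannot hold uniformly in $n$. They do not determine the scaling function at a fixed $n$, such as $n=2$, or for quantum chains.

Earlier work on the question falls into four groups.
\begin{enumerate}
\item Agreement with $f_\KPZ$ was found numerically in the quantum Heisenberg chain \cite{LZP} and in classical Heisenberg chains \cite{DKSD,KP}. It was then found for larger symmetry groups \cite{KIP,Ye}, which led to the proposal that the behavior is \emph{superuniversal}.
\item The full distribution of the transferred spin was observed not to be the Baik--Rains distribution \cite{KSIP,Ros}. On the other hand, \cite{Tak} tested several two-point quantities without adjustable parameters, found agreement with KPZ, and concluded that the KPZ class governs two-point functions only. This is the statement that Theorem~\ref{intro2} addresses.
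\item Generalized hydrodynamics gives a heuristic derivation of the exponent \cite{GV}, for all symmetry groups \cite{IDGVW}. A two-mode hydrodynamic theory that reproduces $f_\KPZ$ was proposed in \cite{DGV}. See \cite{KUD} for recent theoretical work.
\item The function $f_\KPZ$ was derived for stochastic growth models in \cite{PS,FS}. Among deterministic integrable systems, the equilibrium fluctuations of the Toda lattice are analyzed rigorously in \cite{AN}. They are of order $t^{1/2}$ and belong to a different regime.
\end{enumerate}

We borrow several ideas. The gate and its Lax representation come from \cite{KP,KIP}. Our use of the invariance of the product measure parallels the Burke property of stationary polymers \cite{OY}. Encoding a loop factorization by a pair of subspaces goes back to Sato and to \cite{SW}. The loop equations are a case of Voiculescu's identity for the liberation gradient \cite{Voi99}. The polynomials are those of \cite{Sim}, in the basis of \cite{CMV}. What is new is that the loop equations of this chain close and that these polynomials solve them.

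\subsection{Outline}\mbox{}

\smallskip\noindent{\bf Section~\ref{secmodel}:} We introduce the chain of free spins, which is the $n\to\infty$ limit, and state the main results.

\smallskip\noindent{\bf Section~\ref{secfree}:} We justify the limit and reduce the correlation function to a quantity defined on a rectangle of gates.

\smallskip\noindent{\bf Section~\ref{secpoly}:} We collect the facts we need about orthogonal Laurent polynomials.

\smallskip\noindent{\bf Section~\ref{secloop}:} We derive and solve the loop equations. This proves the finite-time formula and is the core of the paper.

\smallskip\noindent{\bf Section~\ref{secasym}:} We take $t\to\infty$. The positivity of the terms in the formula replaces tail estimates.

\smallskip\noindent{\bf Section~\ref{seccomp}:} We compare the limit with the KPZ function. The results on Painlev\'e II that we quote are stated in Appendix~\ref{app}.

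\section{Model and main results}\label{secmodel}

\subsection{The chain of free spins}
Let $\M$ be a unital $C^*$-algebra with a tracial state $\tr$. Subalgebras of $\M$ are \emph{free} if $\tr(m_1\cdots m_k)=0$ whenever each $m_i$ has trace zero and consecutive factors lie in different subalgebras.

\begin{definition}
\emph{Free spins} are self-adjoint elements of $\M$ with $S^2=1$ and $\tr S=0$ that generate free subalgebras. The \emph{free chain} is the dynamics \eqref{gate} started from free spins $(S_x(0))_{x\in\Z}$. Its correlation function is $C(x,t)=\tr(S_x(t)S_0(0))$.
\end{definition}

\begin{proposition}\label{free}
For all $x$ and $t$, $\lim_{n\to\infty}C_n(x,t)=C(x,t)$.
\end{proposition}

\subsection{The correlation function at finite time}
Throughout, $\xi,q\in(0,1)$ are defined by
\[
\tau=\xi^{-1}-\xi,\qquad q=\xi^2 .
\]
For a function $\sigma(\rho)=\sum_k\sigma_k\rho^k$ on the unit circle, let $D_m[\sigma]=\det(\sigma_{i-j})_{i,j=0}^{m-1}$, with $D_0=1$.

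\begin{definition}\label{defabh}
For integers $N,M\ge0$ let $\sigma(\rho)=(1+q\rho)^{-N}(1+q/\rho)^{-M}$ and
\[
h_m=\frac{D_{m+1}[\sigma]}{D_m[\sigma]},\qquad
a_m=\frac{D_m[(1-\rho)\sigma]}{(1+q)^M D_m[\sigma]},\qquad
b_m=\frac{D_m[(1-\rho^{-1})\sigma]}{(1+q)^N D_m[\sigma]}.
\]
A hat on any quantity means that $N$ is replaced by $N+1$.
\end{definition}

\begin{theorem}\label{exact}
Let $-t\le x<t$, $N=\lfloor\frac{t-x-1}2\rfloor$ and $M=\lfloor\frac{t+x+1}2\rfloor$. Then
\begin{equation}\label{eqexact}
\sum_{y\le x}C(y,t)=(1+q)\sum_{m=0}^{M-1}\frac{b_m}{h_m}\big(\hat a_{m+1}-a_m\big).
\end{equation}
\end{theorem}

For example, $t=1$ and $x=0$ give $C(0,1)=q$.

\subsection{The long-time limit}
Let $K_{\Ai}(s,s')=\int_0^\infty\Ai(s+y)\Ai(s'+y)\,\d y$. Then $\FG(s)=\det(1-K_{\Ai})_{L^2(s,\infty)}$. Fredholm determinants are understood as their series expansions.

\begin{definition}\label{defa}
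Let $\varphi_w(s)=e^{w^3/3-ws}-\int_0^\infty e^{wy}\Ai(s+y)\,\d y$, and set
\[
a(s,w)=\frac{\det(1-K_{\Ai}-\varphi_w\otimes\Ai)_{L^2(s,\infty)}}{\FG(s)},\qquad
v(s,w)=\int_{-\infty}^s a(y,w)a(y,-w)\,\d y .
\]
\end{definition}

The numerator of $a$ is the rank-one distribution of Baik, Ben Arous and P\'ech\'e \cite{BBP}. The function $v(r+w^2,w)$ is the one called $g(w,r)$ in \cite[Definition 2.16]{BCFV}. By Lemma~\ref{acdf}, $a(\cdot,w)$ is itself a continuous distribution function. Let $\chi_+$ and $\chi_-$ be independent random variables with distribution functions $a(\cdot,w)$ and $a(\cdot,-w)$, and define
\begin{equation}\label{defPhi}
\Phi(w)=\PP(\chi_+<\chi_-)=\int_\R a(s,w)\,\partial_sa(s,-w)\,\d s,\qquad \V(w)=\operatorname{Var}\max(\chi_+,\chi_-).
\end{equation}
The maximum has distribution function $\partial_sv$, so this is the $\V$ of Theorem~\ref{intro1}.

\begin{theorem}\label{limit}
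For every $\tau>0$ and $w\in\R$,
\[
\lim_{t\to\infty}\sum_{x\le w(2\tau^2t^2)^{1/3}}C(x,t)=\Phi(w).
\]
\end{theorem}

\begin{theorem}\label{compare}\mbox{}
\begin{enumerate}
\item $\Phi=\frac12+\frac14\V'$, and $\V(w)-g(w)=2\int_\R v(s,w)(1-\FG(s))\,\d s>0$.
\item As $w\to\infty$,
\[
1-\Phi(w)\sim\frac{9\sqrt3}{16\pi w^3}\,e^{-8w^3/27},\qquad
1-\Phi_\KPZ(w)\sim\frac{243\sqrt3}{32\pi w^6}\,e^{-8w^3/27}.
\]
\item There are no $c_1>0$ and $c_0\in\R$ such that $\Phi(w)=\Phi_\KPZ(c_1w+c_0)$ for all $w$.
\end{enumerate}
\end{theorem}

\section{Free spins -- Proof of Proposition~\ref{free}}\label{secfree}

Introduce a spectral parameter $\kappa$ and the two Lax operators
\begin{equation}\label{lax}
A(S)=(1-\I\xi S)(1+\I\xi\kappa S),\qquad B(S)=(1+\I\xi S)(1-\I\xi\kappa^{-1}S).
\end{equation}

\begin{lemma}\label{gatelemma}
Let $S,R$ be self-adjoint with $S^2=R^2=1$, and let $(\tilde R,\tilde S)$ be their image under \eqref{gate}. Then $\tilde S+\tilde R=S+R$ and
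\begin{equation}\label{zc}
A(S)B(R)=B(\tilde R)A(\tilde S).
\end{equation}
The pair $(\tilde S,\tilde R)$ is the conjugate of $(S,R)$ by a unitary in the $C^*$-algebra that $S$ and $R$ generate. In particular, applying a gate to two members of a family of free spins gives a family of free spins.
\end{lemma}

\begin{proof}
The element $J$ commutes with $S+R$, which gives the first claim. Moreover $J^*J=2+\tau^2+SR+RS$ commutes with $S$ and $R$. So conjugation by $J$ equals conjugation by the unitary $J|J|^{-1}$, and also conjugation by $(J^*)^{-1}$. This gives the last two claims.

For \eqref{zc}, put $X_1=\I S-\frac\tau2$, $X_2=\I R+\frac\tau2$ and $\lambda=\frac12(\xi+\xi^{-1})\frac{\kappa+1}{\kappa-1}$. Then
\[
A(S)=\xi(\kappa-1)(\lambda+X_1),\qquad B(R)=\xi(1-\kappa^{-1})(\lambda+X_2).
\]
Let $W=X_2-X_1^*=\I J^*$. It commutes with $X_1+X_2$. Since $X_1^*X_1=X_1X_1^*$ is a scalar, we also have $WX_1X_2=X_2X_1W$. Hence $(\lambda+X_1)(\lambda+X_2)=W^{-1}(\lambda+X_2)(\lambda+X_1)W$, which is \eqref{zc}.
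\end{proof}

\begin{proof}[Proof of Proposition~\ref{free}]
The element $J^{-1}$ is a fixed continuous function of the self-adjoint element $S+R$, whose spectrum lies in $[-2,2]$. By induction on $t$, for each $\varepsilon>0$ there is a noncommutative polynomial in finitely many initial spins that approximates $S_x(t)$ within $\varepsilon$ in norm, simultaneously for all $n$ and for the free chain. By Voiculescu's theorem \cite{Voi91}, the expected normalized trace of a polynomial in independent unitarily invariant spins converges to its value on free spins.
\end{proof}

Now take free spins $S_1,\dots,S_N,S,R_1,\dots,R_M$, and put
\[
\Theta_A=A(S_1)\cdots A(S_N),\qquad\Theta_B=B(R_1)\cdots B(R_M).
\]
Using \eqref{zc} a total of $(N+1)M$ times, move all factors $B$ to the left:
\begin{equation}\label{rect}
\Theta_A\,A(S)\,\Theta_B=\tilde\Theta_B\tilde\Theta_A,\qquad\tilde\Theta_B=B(\tilde R_1)\cdots B(\tilde R_M),
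\end{equation}
where $\tilde\Theta_A$ is a product of $N+1$ factors $A$. Define
\[
\Q(N,M)=\sum_{j=1}^M\tr(S\tilde R_j).
\]

\begin{lemma}\label{rectlemma}
For $x,t,N,M$ as in Theorem~\ref{exact}, $\sum_{y\le x}C(y,t)=\Q(N,M)$.
\end{lemma}

\begin{proof}
Draw a line from each site at time $0$, moving right from even sites and left from odd sites. Each gate is a crossing of two lines. We name lines by their starting sites. At time $t$ the sites $y\le x$ are occupied by the odd lines $\le 2M-1$ and the even lines $<-2N$. This family does not contain line $0$. Up to time $t$, its total spin changes only when one of its odd lines crosses an even line $\ge-2N$.

If the two crossing lines are both negative or both positive, the change is free from $S_0(0)$ and does not contribute. The remaining crossings are those of the lines $-2N,\dots,-2,0$ with the lines $1,3,\dots,2M-1$, and all of them occur by time $t$. They form the rectangle of gates in \eqref{rect}, with $S=S_0(0)$. The other spins entering this rectangle are produced by gates that do not involve line $0$, so all entering spins are free by Lemma~\ref{gatelemma}. The contribution is therefore $\sum_j\tr(S(\tilde R_j-R_j))=\Q(N,M)$.
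\end{proof}

\section{Orthogonal Laurent polynomials}\label{secpoly}

Put $\omega(\kappa)=\sigma(\kappa^2)=\omega_+\omega_-$, where
\[
\omega_+=(1+q\kappa^2)^{-N},\qquad\omega_-=(1+q\kappa^{-2})^{-M}.
\]
Thus $\omega=(1+q\kappa^2)\hat\omega$. We write $[f]_j$ for the coefficient of $\kappa^j$ in $f$, and $(f,f')=[ff'\omega]_0$. Then $(f,f')^\wedge$ is the same form with weight $\hat\omega$.

The Toeplitz matrix of $\sigma(-\rho)$ is a product of triangular Toeplitz matrices with symbols $(1-q\rho^{\pm1})^{-1}$. All minors of these are nonnegative. By the Cauchy--Binet formula, all minors of the product are nonnegative and $D_m[\sigma]\ge1$. The non-vanishing of the $D_m$ gives the following uniqueness principle.

\smallskip
(U) \emph{If $f$ is a combination of $\kappa^j$ for $j\in\{j_0,j_0+2,\dots,j_1\}$, and $[f\omega]_j=0$ for these $j$, then $f=0$.}
\smallskip

So there are unique combinations $E_m$ and $E_m^*$ of $\kappa^{-m},\kappa^{-m+2},\dots,\kappa^m$ with
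\[
[E_m]_m=1,\quad [E_m\omega]_j=0\ \ (-m\le j<m),\qquad
[E^*_m]_{-m}=1,\quad [E^*_m\omega]_j=0\ \ (-m<j\le m).
\]
The star is only a label. Cramer's rule and Heine's formula give
\begin{equation}\label{heine}
[E_m\omega]_m=[E_m^*\omega]_{-m}=h_m,\qquad a_m=\omega_-(1)E_m(1),\qquad b_m=\omega_+(1)E_m^*(1).
\end{equation}
Let $\alpha_m=[E_m]_{-m}$ and $\alpha_m^*=[E_m^*]_m$.

The family $E_0,\kappa^{-1}E_0^*,E_1,\kappa^{-1}E_1^*,\dots$ is triangular with respect to $1,\kappa^{-1},\kappa,\kappa^{-2},\dots$. It is therefore a basis of the Laurent polynomials. By the defining conditions and parity,
\begin{equation}\label{orth}
(E_k,E_m^*)=h_m\delta_{km},\qquad(\kappa^{-1}E_k^*,E_m^*)=0 .
\end{equation}

\begin{lemma}\label{rec}
For $m\ge0$, with the last term of \eqref{r4} omitted when $m=0$,
\begin{gather}
E_{m+1}=\kappa E_m+\alpha_{m+1}\kappa^{-1}E_m^*,\qquad E^*_{m+1}=\kappa^{-1}E^*_m+\alpha^*_{m+1}\kappa E_m,\label{r1}\\
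\hat E_{m+1}=\kappa E_m+\hat\alpha_{m+1}\kappa^{-1}E_m^*,\label{r2}\\
(h_m/\hat h_m)\,\hat E_m=E_m-q\hat\alpha_{m+1}E_m^*=(1+q\kappa^2)E_m-q\kappa\hat E_{m+1},\label{r3}\\
\hat E_m^*=E_m^*+q\,(\hat h_m/h_{m-1})\,\kappa E_{m-1}^*.\label{r4}
\end{gather}
\end{lemma}

\begin{proof}
We use $[f\omega]_j=[f\hat\omega]_j+q[f\hat\omega]_{j-2}$. Each of $E_{m+1}$, $E_{m+1}^*$, $\hat E_{m+1}$, $\kappa E_m$ and $\kappa^{-1}E_m^*$ satisfies $[f\omega]_j=0$ for $|j|<m$. In \eqref{r1} and \eqref{r2} the two sides have the same coefficients of $\kappa^{\pm(m+1)}$, so (U) applies to their difference.

The second equality in \eqref{r3} is \eqref{r2}. The product of the right-hand side with $\hat\omega$ is $E_m\omega-q\kappa\hat E_{m+1}\hat\omega$. Its coefficients vanish for $-m\le j<m$, and the coefficient at $j=m$ is $h_m$. By (U) for $\hat\omega$ we get the first equality.

Finally, $\hat E_m^*-E_m^*$ and $\kappa E_{m-1}^*$ are combinations of $\kappa^{-m+2},\dots,\kappa^m$. Their products with $\omega$ have zero coefficients for $-m+2<j\le m$. At $j=-m+2$ the coefficients are $q\hat h_m$ and $h_{m-1}$ respectively. So (U) gives \eqref{r4}.
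\end{proof}

\begin{lemma}\label{pos}
The sequences $a_m$ and $b_m$ are nonnegative and nondecreasing. We have $a_m=h_m=1$ and $\alpha_{m+1}=0$ for $m\ge M$, and $b_m=1$ for $m\ge N$. Moreover $0<\hat h_{m+1}\le h_m\le\hat h_m$.
\end{lemma}

\begin{proof}
By Cramer's rule, each coefficient of $E_m$ or $E_m^*$ is a minor of the Toeplitz matrix of $\sigma(-\rho)$, divided by $D_m[\sigma]$. (The sign of the cofactor is cancelled by the change $\rho\to-\rho$.) So all coefficients are nonnegative, and monotonicity follows from \eqref{r1} at $\kappa=1$. For $m\ge M$ the Laurent polynomial $\kappa^m/\omega_-$ satisfies the definition of $E_m$. Likewise $E_m^*=\kappa^{-m}/\omega_+$ for $m\ge N$. This gives the second claim.

The coefficient of $\kappa^m$ in \eqref{r3} gives $h_m/\hat h_m=1-q\hat\alpha_{m+1}\alpha_m^*\le1$. Next, \eqref{r1} gives $[\kappa^{-1}E_m^*\omega]_{m+1}=-\alpha^*_{m+1}h_m$. Multiply \eqref{r2} by $\omega$ and take the coefficient of $\kappa^{m+1}$. The result is $\hat h_{m+1}=h_m(1-\hat\alpha_{m+1}\alpha^*_{m+1})\le h_m$.
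\end{proof}

\section{Loop equations -- Proof of Theorem~\ref{exact}}\label{secloop}

By Lemma~\ref{rectlemma}, we must show that $\Q(N,M)$ equals the right-hand side of \eqref{eqexact}. Both are real-analytic in $\xi\in[0,1)$. For $\Q$ this holds because the gate is conjugation by $1-\xi^2-\I\xi(S+R)$, which is invertible. So it suffices to prove the identity for Taylor series at $\xi=0$, and in this section $\xi$ is a formal variable. The identities of Sections~\ref{secfree} and~\ref{secpoly} remain valid for formal series. Note that $h_m=1+O(\xi)$.

\subsection{Step 1: Projections}
Let $\mathcal O$ be the algebra of formal power series in $\xi$ with coefficients in the algebraic tensor product $\M\otimes\operatorname{End}\C[\kappa^{\pm1}]$. Functions of $\kappa$ act by multiplication. Let $\E=\tr\otimes\operatorname{id}$. Then $\E[pT]=\E[Tp]$ for $p\in\M$ and $T\in\mathcal O$.

We say that $T$ has \emph{kernel} $k(\kappa,\mu)$ if $(Tf)(\kappa)$ is the constant term in $\mu$ of $k(\kappa,\mu)f(\mu)$. Let $\Pi_0$ be the projection onto the nonnegative powers of $\kappa$. Its kernel is $\sum_{j\ge0}(\kappa/\mu)^j$.

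For $U,V\in1+\xi\mathcal O$ define
\[
\Pi(U,V)=U\Pi_0\big(U\Pi_0+V(1-\Pi_0)\big)^{-1}.
\]
This is the unique element $\Pi\in\mathcal O$ such that
\begin{equation}\label{char}
\Pi U\Pi_0=U\Pi_0,\qquad \Pi V(1-\Pi_0)=0 .
\end{equation}
It is the projection onto the range of $U\Pi_0$ along the range of $V(1-\Pi_0)$. From \eqref{char} we read off two rules. First, $\Pi(GU,GV)=G\,\Pi(U,V)G^{-1}$. Second, $\Pi(U,V)$ is unchanged if $U$ is multiplied on the right by factors $A^{\pm1}$, or $V$ by factors $B^{\pm1}$. Indeed, $A^{\pm1}$ contains only nonnegative powers of $\kappa$, and $B^{\pm1}$ only nonpositive ones.

\subsection{Step 2: The loop equations}

\begin{lemma}\label{loop}
Let $\M_1,\M_2\subset\M$ be free subalgebras. Suppose that $U$ has coefficients in $\M_1$ and $V$ has coefficients in $\M_2$. Then $\Pi=\Pi(U,V)$ satisfies
\begin{align}
\E[p(1-\Pi)]\;\E[p'\Pi]&=0\qquad\text{for }p,p'\in\M_2,\label{loop2}\\
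\E[p\Pi]\;\E[p'(1-\Pi)]&=0\qquad\text{for }p,p'\in\M_1.\label{loop1}
\end{align}
\end{lemma}

\begin{proof}
Enlarge $\M$ by a spin $X$ that is free from it. Put $U_\varepsilon=e^{\I\varepsilon X}Ue^{-\I\varepsilon X}$ and $\Pi_\varepsilon=\Pi(U_\varepsilon,V)$. For every real $\varepsilon$, the algebra $e^{\I\varepsilon X}\M_1e^{-\I\varepsilon X}$ is free from the algebra generated by $\M_2$ and $X$. Hence $\E[Xp\,\Pi_\varepsilon p']$ does not depend on $\varepsilon$ when $p,p'\in\M_2$.

Differentiating \eqref{char} at $\varepsilon=0$ gives $\dot\Pi=(1-\Pi)\dot UU^{-1}\Pi$, where $\dot U=\I(XU-UX)$. We have $U^{-1}\Pi=\Pi_0U^{-1}\Pi$ and $(1-\Pi)UX\Pi_0=(1-\Pi)U\Pi_0X=0$. Therefore $\dot\Pi=\I(1-\Pi)X\Pi$, and
\[
\E\big[Xp(1-\Pi)X\Pi p'\big]=0 .
\]
By freeness, $\tr(XmXm')=\tr m\,\tr m'$ for $m,m'$ in the original algebra. This gives \eqref{loop2}. The same argument, applied to $1-\Pi$ with the roles of $U$ and $V$ exchanged, gives \eqref{loop1}.
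\end{proof}

\subsection{Step 3: A closed recursion}
In the notation of \eqref{rect}, define
\[
P_{N,M}=\E\big[\Pi(\Theta_B,\Theta_A^{-1})\big],\qquad
\tilde\Pi=\Pi\big(A(S)\Theta_B,\Theta_A^{-1}\big),\qquad Y_{N,M}=\E[S\tilde\Pi].
\]
These averages act on scalar Laurent polynomials. Put $z=\I\xi\kappa$.

\begin{proposition}\label{recursion}
Write $P=P_{N,M}$ and $Y=Y_{N,M}$. Then $Y$ is the unique solution of
\begin{equation}\label{ricc}
Y=(1-P)YP,\qquad(1-P-Y)\,\frac{1+z}{1-z}\,(P-Y)=0,
\end{equation}
and
\begin{equation}\label{step}
P_{N+1,M}=\frac12\sum_\pm(1\pm z)^{-1}(P\pm Y)(1\pm z).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{zc}, $A(S)\Theta_B=\Theta_B^\flat A(S^\flat)$, where $\Theta_B^\flat$ is a product of $M$ factors $B$. By Lemma~\ref{gatelemma}, the spins in $\Theta_B^\flat$ and $\Theta_A$ are free. Since $\tilde\Pi=\Pi(\Theta_B^\flat,\Theta_A^{-1})$, we get $\E[\tilde\Pi]=P$. Apply \eqref{loop1} to $\tilde\Pi$ with $p,p'\in\{1,S\}$. This gives $P^2=P$, $PY=0$ and $YP=Y$, so $Y=(1-P)YP$.

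Now move $S$ to the other side. Let
\[
\Pi'=A(S)^{-1}\tilde\Pi A(S)=\Pi\big(\Theta_B,(\Theta_AA(S))^{-1}\big).
\]
Its average is $P_{N+1,M}$. Since $(1\pm S)A(S)=(1\mp\I\xi)(1\pm z)(1\pm S)$, we have
\[
\E[(1\pm S)\Pi']=(1\pm z)^{-1}(P\pm Y)(1\pm z).
\]
Averaging over the sign gives \eqref{step}. Applying \eqref{loop2} to $\Pi'$ with $p=1+S$ and $p'=1-S$ gives the second equation in \eqref{ricc}.

For uniqueness, note that the first equation in \eqref{ricc} implies $(1-P-Y)(P-Y)=-2Y$. The second then reads $Y=(1-P-Y)\frac z{1-z}(P-Y)$. Since $z$ is divisible by $\xi$, this determines the Taylor coefficients of $Y$ one after another.
\end{proof}

\subsection{Step 4: Solving the recursion}
Define two operators on the basis of Section~\ref{secpoly}. Both annihilate every $\kappa^{-1}E_m^*$, and
\[
\mathsf PE_m=E_m,\qquad \mathsf YE_m=-\I\xi\,\hat\alpha_{m+1}\,\kappa^{-1}E_m^* .
\]
By \eqref{orth}, the coefficient of $E_m$ in $f$ is $(f,E_m^*)/h_m$.

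\begin{proposition}\label{solution}
For all $N,M\ge0$ we have $P_{N,M}=\omega_+\mathsf P\omega_+^{-1}$ and $Y_{N,M}=\omega_+\mathsf Y\omega_+^{-1}$.
\end{proposition}

\begin{proof}
We use induction on $N$. For $N=0$ we have $\omega_+=1$ and $P_{0,M}=\E[\Theta_B\Pi_0\Theta_B^{-1}]$. For a single spin, \eqref{lax} gives
\[
\tr\big(B|_\mu^{-1}B|_\kappa\big)=\frac{1+q/(\kappa\mu)}{1+q/\mu^2}.
\]
Peeling off the free factors of $\Theta_B$ one at a time, we see that $P_{0,M}$ has kernel
\[
\Big(1+\frac q{\kappa\mu}\Big)^M\omega_-(\mu)\sum_{j\ge0}\Big(\frac\kappa\mu\Big)^j .
\]
On the other hand, for $N=0$ we have $E_m^*=\kappa^{-m}$, $h_m=1$ and $E_m=\sum_{k\le m}\binom Mkq^k\kappa^{m-2k}$. So the kernel $\sum_mE_m(\kappa)\mu^{-m}\omega_-(\mu)$ of $\mathsf P$ is the same.

Assume the formula for $P_{N,M}$. We show that $(\mathsf P,\mathsf Y)$ satisfies \eqref{ricc}. These equations are unchanged under conjugation by $\omega_+$, so this will identify $Y_{N,M}$. The first equation holds by definition. For the second, put $\lambda_m=h_m/\hat h_m$. Relations \eqref{r2} and \eqref{r3} combine into
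\begin{equation}\label{key}
(1\mp z)(\mathsf P\pm\mathsf Y)E_m=\lambda_m\hat E_m\mp\I\xi\,\hat E_{m+1}.
\end{equation}
Let $T=(1-\mathsf P-\mathsf Y)(1-z)^{-1}$. As $\mathsf P+\mathsf Y$ is idempotent, the upper sign in \eqref{key} gives $\lambda_mT\hat E_m=\I\xi\,T\hat E_{m+1}$. Iterating, $T\hat E_m$ is divisible by every power of $\xi$, and so it vanishes. The lower sign in \eqref{key} now gives $T(1+z)(\mathsf P-\mathsf Y)=0$, as required.

It remains to compute $P_{N+1,M}$. Since $\omega_+=(1-z^2)\hat\omega_+$, equation \eqref{step} becomes
\[
\hat\omega_+^{-1}P_{N+1,M}\,\hat\omega_+=\frac12\sum_\pm(1\mp z)(\mathsf P\pm\mathsf Y)(1\mp z)^{-1}.
\]
We have $(1\mp z)^{-1}\omega=(1\pm z)\hat\omega$. So by \eqref{key}, the right-hand side sends $f$ to
\begin{align*}
&\frac12\sum_\pm\sum_{m\ge0}\frac{\lambda_m\hat E_m\mp\I\xi\hat E_{m+1}}{h_m}\,\big(f,(1\pm\I\xi\kappa)E_m^*\big)^\wedge\\
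&\qquad=\sum_{m\ge0}\bigg(\frac{\hat E_m}{\hat h_m}(f,E_m^*)^\wedge+\frac{q\hat E_{m+1}}{h_m}(f,\kappa E_m^*)^\wedge\bigg)
=\sum_{m\ge0}\frac{\hat E_m}{\hat h_m}(f,\hat E_m^*)^\wedge .
\end{align*}
The last step is \eqref{r4}. The result is $\hat{\mathsf P}f$, which completes the induction.
\end{proof}

\subsection{Step 5: Extracting the correlation}
By \eqref{rect}, the loop $G=\Theta_A^{-1}\tilde\Theta_B$ also equals $A(S)\Theta_B\tilde\Theta_A^{-1}$. The rules of Step 1 give $\tilde\Pi=\Pi(G,G)=G\Pi_0G^{-1}$. Since $\tr S=0$, the function $\tr(SG(\kappa)G(\mu)^{-1})$ vanishes at $\kappa=\mu$. Hence $Y_{N,M}$ has the kernel
\[
k(\kappa,\mu)=\frac{\tr\big(SG(\kappa)G(\mu)^{-1}\big)}{1-\kappa/\mu},
\]
which is a Laurent polynomial at each order in $\xi$.

At $\kappa=1$, both $A(S)$ and $B(S)$ equal the scalar $1+q$, and their $\kappa$-derivatives equal $\I\xi S$ plus a scalar. Therefore
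\[
k(1,1)=-\tr\big(SG'(1)G(1)^{-1}\big)=-\frac{\I\xi}{1+q}\tr\Big(S\sum_j\tilde R_j-S\sum_iS_i\Big)=-\frac{\I\xi}{1+q}\,\Q(N,M).
\]
By Proposition~\ref{solution}, the same kernel is
\[
k(\kappa,\mu)=-\I\xi\,\omega_+(\kappa)\,\omega_-(\mu)\sum_{m=0}^{M-1}\frac{\hat\alpha_{m+1}}{h_m}\,\kappa^{-1}E_m^*(\kappa)E_m^*(\mu),
\]
where Lemma~\ref{pos} truncates the sum. By \eqref{r2} and \eqref{heine} we have $\omega_-(1)\hat\alpha_{m+1}E_m^*(1)=\hat a_{m+1}-a_m$. Comparing the two values of $k(1,1)$ proves Theorem~\ref{exact}.\qed

\section{Asymptotic analysis -- Proof of Theorem~\ref{limit}}\label{secasym}

Let $p=q/(1+q)$. Then $p(1-p)=(\tau^2+4)^{-1}$ and $1-2p=\tau(\tau^2+4)^{-1/2}$. For $t=N+M$ define $L$ by $L^3=\frac t2p(1-p)(1-2p)$. Note that
\begin{equation}\label{scale}
\frac{2L^2}{p(1-p)}=(2\tau^2t^2)^{1/3}.
\end{equation}

\begin{proposition}\label{conv}
Let $t=N+M\to\infty$ with $(M-N)/(2\tau^2t^2)^{1/3}\to w$ and $(m-pt)/L\to s-w^2$. Then
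\[
h_m\to1,\qquad a_m\to a(s,-w),\qquad b_m\to a(s,w).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Fredholm determinants.} Let $\sigma_\pm$ be the two factors of $\sigma$, so that $\omega_\pm(\kappa)=\sigma_\pm(\kappa^2)$. Put $\psi=\sigma_-/\sigma_+$, and expand on the unit circle
\[
\frac{\psi(\rho)}{\psi(1)}=\sum_k\phi_k\rho^k,\qquad\frac{\psi(1)}{\psi(\rho)}=\sum_k\tilde\phi_k\rho^{-k}.
\]
The Borodin--Okounkov formula \cite{BO}, which goes back to \cite{GC}, states that
\[
D_m[\sigma]=Z\det(1-K)_{\ell^2(\Z_{\ge m})},\qquad K(i,j)=\sum_{l\ge1}\phi_{i+l}\tilde\phi_{j+l},
\]
with $Z=\exp\sum_{k\ge1}k(\log\sigma)_k(\log\sigma)_{-k}$. It holds whenever $\log\sigma$ is analytic near the unit circle and has constant term zero.

Apply it also to $(1-r\rho)\sigma$ with $0<r<1$. Then $Z$ is divided by $\sigma_-(1/r)$, the coefficient $\tilde\phi_k$ becomes $\tilde\phi_k-r\tilde\phi_{k+1}$, and $\phi_k$ becomes $\phi_k^{(r)}=\sum_{j\ge0}r^j\phi_{k-j}$. Summation by parts shows that $K(i,j)$ increases by $r\phi_i^{(r)}\tilde\phi_{j+1}$. Since $\tilde\phi_k=0$ for $k>M$, these are determinants of finite matrices, and we may let $r\to1$. We obtain
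\begin{equation}\label{aratio}
a_m=\frac{\det(1-K-K_1)_{\ell^2(\Z_{\ge m})}}{\det(1-K)_{\ell^2(\Z_{\ge m})}},\qquad K_1(i,j)=\Big(1-\sum_{k>i}\phi_k\Big)\tilde\phi_{j+1}.
\end{equation}

\emph{Step 2: Saddle point estimate.} Let $\Lambda(\theta)=\log\frac{1+qe^\theta}{1+q}$ and $\theta=\varepsilon+\I\vartheta$. Then
\[
\phi_k=\frac1{2\pi}\int_{-\pi}^\pi\exp\Big(\tfrac t2\big(\Lambda(\theta)-\Lambda(-\theta)\big)-\tfrac{M-N}2\big(\Lambda(\theta)+\Lambda(-\theta)\big)-k\theta\Big)\,\d\vartheta .
\]
For small $\varepsilon>0$ and $|\vartheta|\le\pi$ we have $|\Lambda(\theta)+\Lambda(-\theta)|\le C|\theta|^2$ and
\[
\Re\big(\Lambda(\theta)-\Lambda(-\theta)\big)=2\varepsilon\Re\Lambda'(\I\vartheta)+O(\varepsilon^3),\qquad
\Re\Lambda'(\I\vartheta)=\frac12-\frac{1-q^2}{2|1+qe^{\I\vartheta}|^2}\le p-c\vartheta^2 .
\]
Write $k=pt+L(y-w^2)$ and take $\varepsilon=\beta/L$, with a constant $\beta\ge1$ that is large in terms of $w$. Since $M-N=O(L^2)$, the integrand is then at most $Ce^{-\beta y-(L\vartheta)^2}$ in absolute value.

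Put $\zeta=L\theta$. The first three derivatives of $\Lambda$ at $0$ are $p$, $p(1-p)$ and $p(1-p)(1-2p)$. By \eqref{scale}, the exponent converges to $\zeta^3/3-w\zeta^2-(y-w^2)\zeta$. Dominated convergence and the shift $\zeta\to\zeta+w$ give
\[
L\phi_k\to e^{w^3/3-wy}\Ai(y),\qquad |L\phi_k|\le Ce^{-y}\quad\text{for }y\ge s-1.
\]
The coefficient $\tilde\phi_k$ is $\phi_k$ with $N$ and $M$ exchanged. So it satisfies the same statements with $-w$ in place of $w$.

\emph{Step 3: Conclusion.} Let $y,y'$ be the rescaled positions of $i,j$. By Step 2,
\[
LK(i,j)\to e^{-wy}K_{\Ai}(y,y')e^{wy'},\qquad LK_1(i,j)\to e^{-wy}\varphi_{-w}(y)\Ai(y')e^{wy'},
\]
and both sequences are bounded by $Ce^{-y'}$. By Hadamard's inequality the Fredholm series converge term by term, with a summable majorant. The factors $e^{-wy}$ and $e^{wy'}$ cancel in the determinants. Thus $D_m[\sigma]/Z\to\FG(s)>0$, which gives $h_m\to1$, and \eqref{aratio} converges to $a(s,-w)$. Finally, $b_m$ is $a_m$ with $N$ and $M$ exchanged.
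\end{proof}

It is convenient to symmetrize $a$ by setting
\[
\mathsf A=e^{ws/2-w^3/6}a(s,w),\qquad\mathsf B=e^{-ws/2+w^3/6}a(s,-w).
\]
With $u$ the Hastings--McLeod function, \eqref{as} reads
\begin{equation}\label{dirac}
\partial_s\mathsf A=\tfrac w2\mathsf A+u\mathsf B,\qquad\partial_s\mathsf B=u\mathsf A-\tfrac w2\mathsf B .
\end{equation}

\begin{lemma}\label{acdf}
The function $a(\cdot,w)$ is a continuous distribution function. Both of its tails decay faster than any exponential, locally uniformly in $w$.
\end{lemma}

\begin{proof}
Lemma~\ref{pos} and Proposition~\ref{conv} show that $a$ is nondecreasing in $s$, with values in $[0,1]$. By Definition~\ref{defa} it tends to $1$ as $s\to\infty$. The bound on the right tail follows by integrating \eqref{as}. By \eqref{dirac}, $\partial_s(\mathsf A+\mathsf B)\ge(u-|w|/2)(\mathsf A+\mathsf B)$. Since $u(s)\to\infty$ as $s\to-\infty$, this gives the bound on the left tail.
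\end{proof}

\begin{proof}[Proof of Theorem~\ref{limit}]
Take $x=\lfloor w(2\tau^2t^2)^{1/3}\rfloor$ in Theorem~\ref{exact}. Then $N+M=t+O(1)$ and $M-N=x+O(1)$. So Proposition~\ref{conv} applies to both $(N,M)$ and $(N+1,M)$. By \eqref{r3} at $\kappa=1$, the $m$-th term on the right-hand side of \eqref{eqexact}, including the factor $1+q$, is
\[
\gamma_m=b_m\Big(\frac{\hat a_{m+1}}{h_m}-\frac{\hat a_m}{\hat h_m}\Big),
\]
and $\gamma_m=0$ for $m\ge M$. Define the complementary terms
\[
\bar\gamma_m=\hat a_{m+1}\Big(\frac{b_{m+1}}{\hat h_{m+1}}-\frac{b_m}{h_m}\Big).
\]
The sum $\gamma_m+\bar\gamma_m$ is the increment of the sequence $\hat a_mb_m/\hat h_m$, which is nonnegative and eventually equal to $1$. Hence $\sum_m\gamma_m+\sum_m\bar\gamma_m\le1$. By Lemma~\ref{pos},
\[
\gamma_m\ge\frac{b_m}{h_m}(\hat a_{m+1}-\hat a_m)\ge0,\qquad
\bar\gamma_m\ge\frac{\hat a_{m+1}}{h_m}(b_{m+1}-b_m)\ge0 .
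\]
Keep only those $m$ whose rescaled position lies in a fixed compact interval. There $h_m\to1$ uniformly, and the monotone sequences $\hat a_m$ and $b_m$ converge to continuous limits. So the Stieltjes sums converge. Enlarging the interval, we get
\[
\liminf\sum_m\gamma_m\ge\Phi(w),\qquad\liminf\sum_m\bar\gamma_m\ge\Phi(-w).
\]
Since $\Phi(w)+\Phi(-w)=1$ by \eqref{defPhi}, it follows that $\sum_m\gamma_m\to\Phi(w)$.
\end{proof}

\section{Comparison with KPZ -- Proof of Theorem~\ref{compare}}\label{seccomp}

Write $\bar F=1-\FG$. Lemma~\ref{acdf} justifies the differentiations under the integral sign below.

\subsection{Proof of (1)}
The distribution $F_w$ has mean zero, so \eqref{BR} gives $v(s,w)=s-w^2+o(1)$ as $s\to\infty$. Hence $\max(\chi_+,\chi_-)$ has mean $w^2$. A centered distribution $F$ has variance $2\int_\R\big(\int_{-\infty}^rF-r_+\big)\d r$. Therefore
\[
\V(w)=2\int_\R\big(v-(s-w^2)_+\big)\,\d s,\qquad g(w)=2\int_\R\big(v\FG-(s-w^2)_+\big)\,\d s .
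\]
This gives the formula for $\V-g$.

Next, $\partial_sv=\mathsf A\mathsf B$. By \eqref{dirac}, $\partial_s(\mathsf A\mathsf B)=u(\mathsf A^2+\mathsf B^2)$ and $\partial_s(\mathsf A^2-\mathsf B^2)=w(\mathsf A^2+\mathsf B^2)$. Equation \eqref{aw} gives
\[
\partial_w(\mathsf A\mathsf B)=u'(\mathsf A^2-\mathsf B^2)-wu(\mathsf A^2+\mathsf B^2)=\partial_s\big(u(\mathsf A^2-\mathsf B^2)-2w\mathsf A\mathsf B\big).
\]
Integrating in $s$,
\begin{equation}\label{dv}
\partial_wv=u(\mathsf A^2-\mathsf B^2)-2w\mathsf A\mathsf B .
\end{equation}
By \eqref{as}, $\int u\mathsf A^2=\Phi(w)$ and $\int u\mathsf B^2=1-\Phi(w)$. Also $\int(\mathsf A\mathsf B-\mathbf 1_{s>w^2})\,\d s=0$, because the mean is $w^2$. Thus $\V'=2(2\Phi-1)$, which proves (1).

\subsection{Proof of (2)}
Put $\mathsf e(s)=e^{ws-w^3/3}$ and $a_\pm=a(s,\pm w)$. By part (1) and \eqref{dv},
\begin{align*}
1-\Phi&=\int_\R u\,\mathsf e^{-1}a_-^2\,\d s,\\
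1-\Phi_\KPZ&=\int_\R\Big(u\,\mathsf e^{-1}a_-^2\big(1-\tfrac12\bar F\big)+\tfrac12u\,\mathsf e\,a_+^2\bar F-w\,a_+a_-\bar F\Big)\,\d s .
\end{align*}

\emph{Step 1: Reduction to Airy integrals.} Let
\[
a_0(s)=\int_{-\infty}^s\Ai(y)\,\mathsf e(y)\,\d y,\qquad\bar F_0(s)=\int_s^\infty(y-s)\Ai(y)^2\,\d y .
\]
We claim that, up to errors $O(e^{-0.31w^3})$,
\begin{equation}\label{airyint}
1-\Phi=\int_\R\Ai\,\mathsf e^{-1}a_0^2\,\d s,\qquad
1-\Phi_\KPZ=\int_\R\Big(\Ai\,\mathsf e^{-1}a_0^2+\tfrac12\Ai\,\mathsf e\,\bar F_0-w\,a_0\bar F_0\Big)\,\d s .
\end{equation}
These errors are negligible, since $8/27<0.31$.

Let $\mathsf u(s)=\exp(-\frac23s_+^{3/2})$. Write $\lesssim$ for an inequality up to a factor that is polynomial in $w$ and $|s|$. By Appendix~\ref{app},
\[
u,|\Ai|\lesssim\mathsf u,\qquad|u-\Ai|\lesssim\mathsf u^3,\qquad\bar F,\bar F_0\lesssim\mathsf u^2,\qquad|\bar F-\bar F_0|\lesssim\mathsf u^4 .
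\]
Integrating \eqref{as} gives $a_-=\int_{-\infty}^su\,\mathsf e\,a_+$ and $1-a_+=\int_s^\infty u\,\mathsf e^{-1}a_-$. The function $\mathsf u\mathsf e$ increases on $s\le w^2$, and equals $1$ at its maximum $s=w^2$.

For $s\ge w^2$ we use $a_\pm\le1$ and $|a_0|\lesssim1$. All integrands are then $\lesssim\mathsf u\mathsf e^{-1}+\mathsf u^2$, so this range contributes $\lesssim e^{-4w^3/3}$.

For $s\le w^2$ we obtain, in this order,
\[
a_-,|a_0|\lesssim\mathsf u\mathsf e,\qquad1-a_+\lesssim\mathsf u^2,\qquad|a_--a_0|\lesssim\sup_{y\le s}\mathsf u(y)^3\mathsf e(y).
\]
So the integrands differ from those in \eqref{airyint} by $\lesssim\mathsf u(s)^2\sup_{y\le s}\mathsf u(y)^3\mathsf e(y)$. The function $\mathsf u^3\mathsf e$ increases up to $s=w^2/9$, where it attains its maximum $e^{-8w^3/27}$. For $s\le w^2/9$ the bound is thus $\mathsf u^5\mathsf e$, which is at most $e^{-8w^3/25}$ and decays like $e^{ws}$ for $s<0$. For $s\ge w^2/9$ the bound is at most $e^{-28w^3/81}$. This proves the claim.

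\emph{Step 2: Laplace's method.} Insert $\Ai(s)=\frac1{2\pi\I}\int e^{\zeta^3/3-\zeta s}\,\d\zeta$, integrated over $\zeta=\frac w3+\I y$ with $y\in\R$. Each term of \eqref{airyint} contains three Airy functions. The definition of $a_0$ produces a factor $(w-\zeta)^{-1}$, and that of $\bar F_0$ a factor $(\zeta+\zeta')^{-2}$. By Fourier inversion, the integral over $s$ imposes $y_1+y_2+y_3=0$.

Put $\nu_j=w-\zeta_j=\frac{2w}3-\I y_j$ and $|y|^2=y_1^2+y_2^2+y_3^2$. Then
\[
\tfrac13\big(\zeta_1^3+\zeta_2^3+\zeta_3^3-w^3\big)=-\nu_1\nu_2\nu_3=-\tfrac8{27}w^3-\tfrac w3|y|^2-\I y_1y_2y_3 .
\]
Both integrals in \eqref{airyint} therefore have the form
\[
\frac{e^{-8w^3/27}}{4\pi^2}\int_{\R^2}e^{-\frac w3|y|^2-\I y_1y_2y_3}\,H\,\d y_1\d y_2 .
\]
For the first, $H=(\nu_2\nu_3)^{-1}=\frac9{4w^2}+O(|y|w^{-3})$. For the second, $H=(\nu_2\nu_3)^{-1}+\frac12\nu_1^{-2}-w\nu_1^{-3}$. We may replace the latter by its average over permutations of the indices:
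\[
\frac16\Big(\sum_j\nu_j^{-1}\Big)^2-\frac w3\sum_j\nu_j^{-3}=\frac{81|y|^2}{8w^4}+O(|y|^3w^{-5}).
\]
Both expansions are uniform in $y$, since $|\nu_j|\ge2w/3$. After rescaling $y$ by $w^{-1/2}$, the phase tends to zero and dominated convergence applies. The Gaussian weight has total mass $\sqrt3\pi/w$, and the mean of $|y|^2$ under it is $3/w$. The two integrals are thus asymptotic to
\[
\frac{\sqrt3}{4\pi w}\cdot\frac9{4w^2}\,e^{-8w^3/27}\qquad\text{and}\qquad\frac{\sqrt3}{4\pi w}\cdot\frac{243}{8w^5}\,e^{-8w^3/27}.
\]
This proves (2).

\subsection{Proof of (3)}
Suppose that $\Phi(w)=\Phi_\KPZ(c_1w+c_0)$. In (2), the cubic term of the exponent forces $c_1=1$, and the quadratic term then forces $c_0=0$. But the powers of $w$ in front of the exponentials differ, which is a contradiction.\qed

\appendix
\section{Painlev\'e II}\label{app}

We use the following known results. The normalization is that of \cite{PS}, except that our $u$ is positive.

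The Hastings--McLeod function \cite{HM} is the solution of $u''=su+2u^3$ with $u\sim\Ai$ as $s\to\infty$. It is positive, and $u(s)\sim\sqrt{-s/2}$ as $s\to-\infty$. The equation shows that $u'$ grows at most polynomially, and that $u-\Ai=O(e^{-2s^{3/2}})$ as $s\to\infty$. By \cite{TW},
\[
\FG(s)=\exp\Big(-\int_s^\infty(y-s)u(y)^2\,\d y\Big).
\]

By \cite{Baik}, the function $a(s,w)$ of Definition~\ref{defa} is the solution of the Lax pair for Painlev\'e II that was introduced in \cite{BR}. It satisfies
\begin{align}
\partial_sa(s,w)&=u(s)\,e^{w^3/3-ws}\,a(s,-w),\label{as}\\
\partial_wa(s,w)&=u(s)^2a(s,w)-\big(u'(s)+wu(s)\big)e^{w^3/3-ws}\,a(s,-w).\label{aw}
\end{align}
Finally, by \cite{BR,PS}, the Baik--Rains distribution is given by \eqref{BR} with $v$ as in Definition~\ref{defa}, and it has mean zero.

\end{document}
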